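\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand\abs[1]{\left|#1\right|}
\newcommand\norm[1]{\left\lVert#1\right\rVert}
\newcommand\jb[1]{\langle #1\rangle}

\title[Failure of Self-Similarity]{On the Failure of Self-Similarity after Singularities of Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

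\begin{document}

\begin{abstract}
We show that a mean curvature flow need not be asymptotically self-expanding after a singularity. In $\R^{n+1}$, $n\ge3$, we construct a closed embedded flow that is smooth except at one time and whose forward tangent flows at a singular point are breathers, none of them self-expanding. In fact, every transitive compact dynamical system with finitely many fixed points occurs as the action of the dilations on the set of forward tangent flows. The examples come from an infinite-dimensional family of smooth flows out of $\cC\times\R^k$, which exists whenever the cone $\cC$ has an unstable self-expander.
\end{abstract}
\maketitle

\section{Introduction}

A family $\cM=\{M_t\}_{t\in I}$ of properly embedded hypersurfaces in $\R^{n+1}$ is a \emph{mean curvature flow} (MCF) if
\begin{equation}\label{mcf}
\left(\frac{\partial X}{\partial t}\right)^\perp=\mathbf H_{M_t}.
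\end{equation}
The equation is preserved by the parabolic dilations
\[
(\cD_\sigma\cM)_t=e^{-\sigma/2}M_{e^\sigma t},\qquad\sigma\in\R.
\]
Suppose the flow is singular at the point $p$ at time $0$ and continues afterwards. The subsequential limits of $\cD_\sigma(\cM-p)$ as $\sigma\to-\infty$ are the tangent flows at $(p,0)$. By Huisken's monotonicity formula \cite{Huisken}, they are self-shrinking for $t<0$. We call their restrictions to $t>0$ the \emph{forward tangent flows}. A flow on $(0,\infty)$ is \emph{self-expanding} if it is fixed by every $\cD_\sigma$. It then has the form $\sqrt t\,\Gamma$, where $\Gamma$ is a \emph{self-expander}:
\begin{equation}\label{expander}
\mathbf H_\Gamma=\frac{X^\perp}{2}.
\end{equation}
For the rescaled flow $\tilde M_s=e^{-s/2}M_{e^s}$, the dilations are time translations and the self-expanders are the static solutions.

A basic question is whether Huisken's theorem has a counterpart after the singular time: \emph{are forward tangent flows self-expanding?} See \cite{Ilmanen} and the discussion in \cite[Section 1.2]{CDHS}. The question is delicate because the continuation need not be unique \cite{AIC,IW}. In particular, a flow coming out of a cone need not inherit the scale invariance of the cone. Ilmanen \cite[Lecture 2, Section F]{Ilmanen} predicted non-self-similar flows that connect one self-expander to another. L.~Chen \cite{ChenL} constructed an $I$-parameter family of flows emanating from any asymptotically conical self-expander of index $I$, and proved a corresponding uniqueness theorem for generic cones. All of these flows become self-expanding as $t\to0$.

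The known results at isolated conical singularities point in the same direction. The relative expander entropy of Deruelle--Schulze \cite{DS} and Bernstein--Wang \cite{BW} gives a gradient structure to trapped flows out of a cone with smooth link. Chodosh--Daniels-Holgate--Schulze \cite{CDHS} proved, for $2\le n\le6$, that the outermost flows from an isolated conical singularity are modeled on self-expanders. J.~Chen \cite{ChenJ} showed that every self-expander of the cone models some continuation, provided the singular time slice converges to the cone at a power rate.

In this article we show that the answer is negative in general, even for closed embedded flows that are smooth at every time but one. Let $\{M_t\}_{t<0}$ be a smooth flow of closed hypersurfaces whose singular set at time $0$ is $Y$. A \emph{regular continuation} is a smooth MCF $\{M_t\}_{t\in(0,T]}$ of closed embedded hypersurfaces with $\abs{A}\le Ct^{-1/2}$, such that the two flows fit together smoothly away from $Y\times\{0\}$ and $\mathcal H^n\llcorner M_t$ is weakly continuous at $t=0$. The combined flow is then a unit-regular, cyclic, integral Brakke flow of multiplicity one, and it satisfies Brakke's inequality with equality.

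\begin{thm}\label{main}
For every $n\ge3$ there is a smooth MCF $\{M_t\}_{t\in[-T_0,0)}$ of closed embedded hypersurfaces in $\R^{n+1}$, which becomes singular at time $0$ exactly along a round $(n-2)$-sphere $Y$, with the following property. Given $\sigma_0>0$ and a countable set $Y'\subset Y$, there is a regular continuation whose forward tangent flows at each point of $Y'$ form a periodic orbit of $\cD_\sigma$ with minimal period $\sigma_0$.

In particular, at these points no forward tangent flow is self-expanding, and the forward tangent flow is not unique, even up to rotation.
\end{thm}

The set $Y'$ may be dense in $Y$. Before the singular time the flow is as simple as possible: it is of Type I, and its unique tangent flow at each point of $Y$ is $\sqrt{-t}\,\Sigma\times\R^{n-2}$ for a smooth asymptotically conical self-shrinker $\Sigma\subset\R^3$.

The forward tangent flows in Theorem \ref{main} come out of a product cone. Our second result describes a large family of such flows. Let
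\[
\cB=\{h:\R\to[0,1]\ :\ h\text{ is $1$-Lipschitz}\},
\]
with the topology of locally uniform convergence. It is a compact space on which $\R$ acts by translations.

\begin{thm}\label{model}
Let $m\ge2$, $k\ge1$ and $n=m+k$. Suppose $\Gamma\subset\R^{m+1}$ is a connected unstable self-expander asymptotic to a smooth cone $\cC$. Then to each $h\in\cB$ one can assign a smooth, properly embedded MCF $\cN^h=\{N^h_t\}_{t>0}$ in $\R^{n+1}$ such that:
\begin{enumerate}[label=(\alph*)]
\item $\abs A\le Ct^{-1/2}$, and $\mathcal H^n\llcorner N^h_t\to\mathcal H^n\llcorner(\cC\times\R^k)$ as $t\to0$;
\item $N^0_t=\sqrt t\,\Gamma\times\R^k$, and $\cD_\sigma\cN^h=\cN^{h(\cdot+\sigma)}$ for all $\sigma\in\R$;
\item $h\mapsto\cN^h$ is continuous for locally smooth convergence;
\item if $h\ne h'$, then no element of $O(n+1)$ maps $\cN^h$ to $\cN^{h'}$.
\end{enumerate}
\end{thm}

A nonconstant periodic $h$ gives an expanding breather, that is, a periodic orbit of the rescaled flow. A nonzero compactly supported $h$ gives an orbit homoclinic to $\Gamma\times\R^k$. Consequently, no quantity can be monotone along all rescaled flows out of $\cC\times\R^k$ and constant only on self-expanders. In this sense there is no general forward monotonicity formula.

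All of this behavior is seen by the closed flow of Theorem \ref{main}. Let $\mathcal A(h)\subset\cB$ be the set of subsequential limits of $h(\cdot+\sigma)$ as $\sigma\to-\infty$.

\begin{thm}\label{realization}
The flow in Theorem \ref{main}, together with a family $\cN^h$ as in Theorem \ref{model} for $m=2$, can be chosen so that the following holds. For every $p\in Y$ and $h\in\cB$ there is a regular continuation whose forward tangent flows at $p$ are exactly the flows $\cN^g$, $g\in\mathcal A(h)$. At every other point of $Y$ its only forward tangent flow is $\cN^0$.
\end{thm}

Here the ambient space at each point of $Y$ is identified with $\R^3\times\R^{n-2}$ by a rotation. We call a continuous $\R$-action on a compact metric space $K$ \emph{transitive} if $K$ is the $\alpha$-limit set of one of its points.

\begin{cor}\label{universal}
Let $K$ be a transitive $\R$-action whose fixed point set is finite or, more generally, embeds in an interval. Then the flow of Theorem \ref{main} has a regular continuation for which the action of $\cD_\sigma$ on the forward tangent flows at $p$ is topologically conjugate to $K$. It also has a single regular continuation for which every $\cN^g$, $g\in\cB$, is a forward tangent flow at $p$.
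\end{cor}

For instance, $K$ may be an irrational flow on a torus or the geodesic flow of a closed hyperbolic surface.

\begin{rem}
We make no claim about flows in $\R^3$ or about outermost flows. The outermost flows of our example are rotationally symmetric, and the continuations in Theorem \ref{main} break this symmetry.
\end{rem}

The mechanism is the following. An unstable eigenfunction $\phi$ of $\Gamma$, with growth rate $\mu$, gives the solutions $t^{\mu+1/2}\phi(x/\sqrt t)\,v(y,t)$ of the linearized flow on $\sqrt t\,\Gamma\times\R^k$. Here $v$ is any solution of the heat equation on $\R^k\times(0,\infty)$. When $k=0$, $v$ is a constant, and one obtains the linearization of the flows in \cite{ChenL}. When $k\ge1$, $v$ may blow up like $t^{-\mu}$ as $t\to0$, and the solution then stays visible at every scale. There is no spectral gap in this regime, so the usual invariant manifold construction \cite{CM,ChenL} does not apply. We replace it by a splitting that depends on both time and frequency. This gives a right inverse of the linearized operator that commutes with dilations (Proposition \ref{right-inverse}), and so the linear dynamics carries over exactly to the nonlinear flow.

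Several ideas have precedents. That a singular line leaves room for a choice at each of its points appears in \cite[Lecture 2, Section F]{Ilmanen}, in a speculative example of White with two crossing planes. Ilmanen asks there about choices invariant under a discrete group of homotheties. Topping \cite{Topping} constructed expanding Ricci breathers from discretely self-similar initial data; in our case the initial datum is an exact cone. Complicated scaling dynamics for the linear heat equation is known from \cite{CDW}. Closed flows with prescribed tangent flows, including products, were constructed in \cite{LZ,CLSZ}. Our gluing after the singular time follows the scheme used in \cite{ChenJ} for an isolated singularity; see also \cite{Lavoyer} for Ricci flow from edges. Finally, the cone that we use is due to Hoffman--Mart\'in--White \cite{HMW}.

The plan of the article is as follows. Section \ref{prelim} fixes notation and collects facts about normal graphs and self-expanders. Theorem \ref{model} is proved in Section \ref{cone-section}. Section \ref{backward-section} constructs the closed flow up to its singular time. Section \ref{forward-section} constructs the continuations and proves the remaining results. The appendix provides the unstable self-expander.

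\section{Preliminaries}\label{prelim}

\subsection{Notations}
Throughout, $m\ge2$, $k\ge1$, $n=m+k$, and $X=(x,y)\in\R^{m+1}\times\R^k$. We write $\jb z=(1+\abs z^2)^{1/2}$. We fix $\alpha\in(0,1)$ and a smooth even function $\psi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$.

A cone $\cC\subset\R^{m+1}$ is \emph{smooth} if its link is a closed embedded hypersurface of $\mathbb S^m$. A smooth properly embedded hypersurface $\Gamma$ is \emph{asymptotic} to $\cC$ if $\lambda\Gamma\to\cC$ smoothly, with multiplicity one, away from the origin as $\lambda\to0$.

Suppose such a $\Gamma$ is a self-expander or a self-shrinker, and let $\Gamma_t=\sqrt{\abs t}\,\Gamma$ be its flow. By \eqref{mcf}, the flow extends smoothly to $t=0$ away from the origin. By scaling, there is $R$ such that, outside a ball of radius comparable to $R\sqrt{\abs t}$, $\Gamma_t$ is the normal graph over $\cC\cap\{\abs x\ge R\sqrt{\abs t}\}$ of a function $g_\Gamma$ with
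\begin{equation}\label{ends}
\abs{\nabla^i\partial_t^jg_\Gamma}\le C_{ij}\abs x^{1-i-2j},\qquad\abs{\nabla^ig_\Gamma}\le C_i\abs t\abs x^{-1-i}.
\end{equation}
In particular $\abs{A_\Gamma}(\xi)\le C\jb\xi^{-1}$.

\subsection{Function spaces}
Let $S=\{S_t\}_{t\in I}$ be a smooth family of properly embedded hypersurfaces, not necessarily a MCF. We denote its unit normal by $\nu$, its mean curvature vector by $H\nu$ and its normal velocity by $V\nu$. Time derivatives of functions on $S$ are taken along normal trajectories.

We use two scale functions: $r=\sqrt t$ at positive times, and $r=\rho:=(\abs x^2+\abs t)^{1/2}$ at negative times. Given a point $Z$ of the spacetime track, translate $Z$ to the origin and dilate parabolically by $r(Z)^{-1}$. We say that $S$ has \emph{bounded geometry at scale $r$} if, in a backward parabolic cylinder of fixed small size, the result is a single graph over its tangent plane, with each derivative bounded independently of $Z$. Cylinders are truncated at the initial time of $I$ if necessary.

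Let $\abs{\cdot}_{l,\alpha;Z}$ be the parabolic $C^{l,\alpha}$ norm in these dilated graph coordinates, and put
\[
[w]_2(Z)=r(Z)^{-1}\abs w_{2,\alpha;Z},\qquad[f]_0(Z)=r(Z)\abs f_{0,\alpha;Z}.
\]
For a positive weight $W$ and $l=0,2$, let $\cX^l(W)$ be the Banach space with norm $\norm\cdot_{l,W}=\sup[\,\cdot\,]_l/W$. All our weights are comparable to constants on each cylinder. For
\[
\cL=\partial_t-\Delta_{S_t}-\abs A^2,
\]
the Schauder estimates \cite{LSU} give
\begin{equation}\label{schauder}
\norm w_{2,W}\le C\Big(\norm{\cL w}_{0,W}+\sup\frac{\abs w}{rW}\Big).
\end{equation}
If $I$ contains an initial time, the correspondingly weighted $C^{2,\alpha}$ norm of the initial value is added on the right.

\subsection{Normal graphs}
\begin{lem}\label{graphs}
Suppose $S$ has bounded geometry at scale $r$, and $\sup[w]_2$ and $\sup[w']_2$ are sufficiently small.
\begin{enumerate}[label=(\alph*)]
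\item The normal graphs of $w$ are embedded and satisfy $\abs A\le C/r$. They move by mean curvature if and only if
\begin{equation}\label{graph-eq}
\cF(w):=\cL w-Q(w)=E,\qquad E:=H-V,
\end{equation}
where $Q(0)=0$ and
\begin{align}
[Q(w)-Q(w')]_0&\le C([w]_2+[w']_2)[w-w']_2,\label{Q1}\\
[Q(w+w')-Q(w)-Q(w')]_0&\le C[w]_2[w']_2.\label{Q2}
\end{align}
\item Suppose a second family $S'$ is parametrized over $S$ near $Z$ by a map which, after dilation by $r(Z)^{-1}$ and a rigid motion, is $\vartheta$-close to the inclusion in $C^{10}$, with $\vartheta$ small. Then, at $Z$,
\[
[(\cL_S-\cL_{S'})w]_0+[\cF_S(w)-\cF_{S'}(w)]_0\le C\vartheta[w]_2.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Embeddedness and the curvature bound follow from bounded geometry. With $d\nu=-A$, the vector
\begin{equation}\label{normal}
\nu_w=\nu-(I-wA)^{-1}\nabla w
\end{equation}
is normal to the graph. Since $\partial_t\nu=-\nabla V$, the inner product of the velocity of the graph with $\nu_w$ is
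\[
V+\partial_tw+w\nabla V\cdot(I-wA)^{-1}\nabla w.
\]
The inner product of its mean curvature vector with $\nu_w$ is $H+\Delta w+\abs A^2w$ plus terms that are at least quadratic in $(w,\nabla w,\nabla^2w)$. This gives \eqref{graph-eq}.

In dilated coordinates, $Q$ is a smooth function of $(w,\nabla w,\nabla^2w)$ and of the $3$-jet of a parametrization of $S$, and it vanishes to second order at $w=0$. The coefficients of $\cL$ depend smoothly on the same jet. Taylor's formula gives \eqref{Q1}, \eqref{Q2} and (b).
\end{proof}
Small solutions of \eqref{graph-eq} are smooth and satisfy interior estimates of every order at scale $r$. We use this without further comment.

\subsection{Self-expanders}
Let $\Gamma\subset\R^{m+1}$ be a connected self-expander asymptotic to $\cC$, with position vector $\xi$. Its stability operator is
\[
L=\Delta_\Gamma+\tfrac12\xi\cdot\nabla+\abs{A_\Gamma}^2-\tfrac12.
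\]
We call $\Gamma$ \emph{unstable} if $\int\zeta L\zeta\,e^{\abs\xi^2/4}>0$ for some $\zeta\in C_c^\infty(\Gamma)$. By \eqref{expander}, $(\Delta+\frac12\xi\cdot\nabla)\abs\xi^2=2m+\abs\xi^2$. Hence
\begin{equation}\label{powers}
L\jb\xi^{-j}=\Big(-\frac{j+1}2+O(\jb\xi^{-2})\Big)\jb\xi^{-j}\qquad(j\in\R).
\end{equation}
With these barriers, the bounded solutions of $\partial_su=Lu$ obey the maximum principle. They define a strongly continuous semigroup $e^{sL}$ on $C_0(\Gamma)$, the space of continuous functions vanishing at infinity. All operator norms below refer to this space.

\begin{lem}\label{spectral}
Suppose $\Gamma$ is unstable. There are constants $\Lambda,\mu_*>0$ and a projection $\Pi$ onto a finite-dimensional subspace $\cU\subset C_0(\Gamma)$, commuting with $e^{sL}$, such that for all $s\ge0$ and $\epsilon>0$,
\[
\norm{e^{sL}}\le e^{\Lambda s},\qquad\norm{e^{sL}(1-\Pi)}\le C_\epsilon e^{\epsilon s},\qquad\norm{e^{-sL}\Pi}\le Ce^{-\mu_*s}.
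\]
Moreover, there are $\mu\ge\mu_*$ and $\phi\not\equiv0$ with $L\phi=\mu\phi$ and $\abs\phi\le C\jb\xi^{-1}$.
\end{lem}
\begin{proof}
Let $L_0=L-\abs{A_\Gamma}^2$. The maximum principle gives the first bound, and also $\norm{e^{sL_0}}\le e^{-s/2}$. For $\norm f_\infty\le1$, the functions
\[
e^Lf-e^{L_0}f=\int_0^1e^{(1-s)L}\abs{A_\Gamma}^2e^{sL_0}f\,ds
\]
are bounded by $C\jb\xi^{-2}$, by \eqref{powers}. They are locally equicontinuous by interior estimates. So $e^L-e^{L_0}$ is compact, and the essential spectral radius of $e^L$ is at most $e^{-1/2}$.

The spectrum of $e^L$ in $\{\abs z>1\}$ therefore consists of finitely many eigenvalues of finite algebraic multiplicity. Let $\Pi$ be their Riesz projection. The other two bounds follow from the spectral radius formula, applied to $e^L$ on $\ker\Pi$ and to its inverse on $\cU$.

The principal Dirichlet eigenvalues $\mu_R$ of $L$ on $\Gamma\cap B_R$ increase to some $\mu\in(0,\infty)$, because $\Gamma$ is unstable and $A_\Gamma$ is bounded. Normalize the nonnegative eigenfunctions $\phi_R$ to have maximum $1$. Outside a fixed ball we have $\abs{A_\Gamma}^2<\frac12$ and $L\jb\xi^{-1}<0$. The maximum principle then gives $\phi_R\le C\jb\xi^{-1}$ for large $R$. Thus the maxima are attained in a fixed compact set, and a subsequence converges to the required $\phi$. Since $e^L\phi=e^\mu\phi$, we have $\phi\in\cU$ and $\mu\ge\mu_*$.
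\end{proof}

\section{Existence of recurrent flows out of cones}\label{cone-section}

In this section $\Gamma$ is as in Theorem \ref{model} and $S_t=\sqrt t\,\Gamma\times\R^k$. This flow has bounded geometry at scale $\sqrt t$, and $E=0$. We rescale the variable $x$ only. If
\[
\xi=x/\sqrt t,\qquad w=\sqrt t\,u(\xi,y,t),\qquad f=t^{-1/2}F(\xi,y,t),
\]
then $\cL w=f$ becomes
\begin{equation}\label{linear}
t\,\partial_tu=Lu+t\Delta_yu+F.
\end{equation}
The propagator of the homogeneous equation is
\[
U(t,\tau)=e^{\log(t/\tau)L}\,e^{(t-\tau)\Delta_y},\qquad0<\tau\le t.
\]
We fix
\[
a=\min\{\tfrac12,\mu_*\},\qquad\omega(X,t)=\jb{X/\sqrt t}^{-a}.
\]
The dilations act on heights by $w\mapsto e^{-\sigma/2}w(e^{\sigma/2}X,e^\sigma t)$, and on sources by $f\mapsto e^{\sigma/2}f(e^{\sigma/2}X,e^\sigma t)$. They are isometries of $\cX^2(\omega)$ and $\cX^0(\omega)$, respectively.

\begin{prop}\label{right-inverse}
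\leavevmode
\begin{enumerate}[label=(\roman*)]
\item On the time interval $(0,\infty)$, the operator $\cL$ has a bounded linear right inverse $G:\cX^0(\omega)\to\cX^2(\omega)$ that commutes with the dilations.
\item Let $0<\kappa<\mu_*$. On $(0,T]$, there is a linear map $G$, defined for those $f\in\cX^0(t^\kappa)$ that vanish for $\abs x\ge1$, such that $\cL Gf=f$ and $\norm{Gf}_{2,t^\kappa}\le C\norm f_{0,t^\kappa}$. The constant $C$ does not depend on $T$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $f$ have norm at most $1$. In case (i) put $T=\infty$ and $(\theta,b)=(a/2,a)$. In case (ii) put $(\theta,b)=(\kappa,0)$. In both cases $0<\theta<\mu_*$ and $0\le b<k$. The function $F$ is a continuous function of $(y,t)$ with values in $C_0(\Gamma)$, and
\[
\norm{F(\cdot,y,t)}_\infty\le\varpi(y,t):=t^\theta(t+\abs y^2)^{-b/2}.
\]

\emph{Step 1: the formula.} Let $\Pi_\tau$ be the composition of $\Pi$ with the Fourier multiplier $\psi(\tau\abs\zeta^2)$, where $\zeta$ is dual to $y$. It selects the unstable modes whose frequency is at most of order $\tau^{-1/2}$. Since $\cU$ is finite-dimensional and $\psi$ has compact support, $U(t,\tau)\Pi_\tau$ makes sense for $\tau>t$ as well. Define
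\begin{equation}\label{G}
u(t)=\int_0^tU(t,\tau)(1-\Pi_\tau)F(\tau)\frac{d\tau}\tau-\int_t^TU(t,\tau)\Pi_\tau F(\tau)\frac{d\tau}\tau,
\end{equation}
and $Gf=\sqrt t\,u$.

\emph{Step 2: convergence.} Call $K$ a kernel of size $M$ at scale $l$ if $\abs{K(y)}\le Ml^{-k}\jb{y/l}^{-k-2}$. Since $b<k$, such a kernel satisfies
\begin{equation}\label{convolution}
\abs K*\abs\cdot^{-b}\le CM(l^2+\abs y^2)^{-b/2}.
\end{equation}
Together with Peetre's inequality for $\tau\in[t/2,t]$, this gives
\begin{equation}\label{heat}
e^{(t-\tau)\Delta_y}\varpi(\tau)\le C(\tau/t)^\theta\varpi(t),\qquad0<\tau\le t.
\end{equation}
Write $1-\Pi_\tau=(1-\Pi)+\Pi\,(1-\psi(\tau\abs\zeta^2))$. We estimate the three resulting integrands in $C_0(\Gamma)$, at a fixed $y$.

By Lemma \ref{spectral} with $\epsilon=\theta/2$ and by \eqref{heat}, the term containing $1-\Pi$ is at most
\begin{equation}\label{stable-part}
C(\tau/t)^{\theta/2}\varpi(t).
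\end{equation}

The second term contains the multiplier $e^{-(t-\tau)\abs\zeta^2}(1-\psi(\tau\abs\zeta^2))$. Suppose $\tau\le t/2$, and use the variable $\zeta'=\sqrt t\,\zeta$. The multiplier is supported in $\abs{\zeta'}^2\ge t/\tau$ and decays like $e^{-\abs{\zeta'}^2/2}$. So each of its Schwartz seminorms is $O((\tau/t)^N)$ for every $N$, and its kernel has size $C_N(\tau/t)^N$ at scale $\sqrt t$. For $t/2\le\tau\le t$, the kernel is the heat kernel minus a kernel of bounded size at scale $\sqrt t$. Taking $N=\Lambda+1$, we find that the second term is at most $C(\tau/t)\varpi(t)$.

In the last integral of \eqref{G} we have $\tau\ge t$. In the variable $\sqrt\tau\,\zeta$, the multipliers $e^{(\tau-t)\abs\zeta^2}\psi(\tau\abs\zeta^2)$ form a bounded family in $C_c^\infty$. Their kernels have bounded size at scale $\sqrt\tau$. By Lemma \ref{spectral} and \eqref{convolution}, the integrand is at most
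\[
C(t/\tau)^{\mu_*}\varpi(\tau)\le C(t/\tau)^{\mu_*-\theta}\varpi(t).
\]

All three bounds are integrable against $d\tau/\tau$. Hence $\abs u\le C\varpi$.

\emph{Step 3: the equation.} For $t_0<t$, composing the operators in \eqref{G} gives
\[
u(t)=U(t,t_0)u(t_0)+\int_{t_0}^tU(t,\tau)F(\tau)\frac{d\tau}\tau.
\]
This is Duhamel's formula for \eqref{linear}. Since $f$ is H\"older continuous, $w=Gf$ is a classical solution of $\cL w=f$. Part (ii) now follows from \eqref{schauder}.

\emph{Step 4: decay in $x$.} In case (i) we know that $\abs w\le C\sqrt t\jb{y/\sqrt t}^{-a}$. Since $\abs A^2\le Ct^{-1}\jb\xi^{-2}$, it follows that
\[
\abs{(\partial_t-\Delta)w}\le Ct^{-1/2}\omega.
\]
Let $q=t+\abs X^2$. Along a MCF we have $(\partial_t-\Delta)q=1-2n$ and $\abs{\nabla q}^2\le4q$. Therefore
\[
(\partial_t-\Delta)q^{-a/2}\ge\tfrac a2(2n-5-2a)q^{-a/2-1}\ge0,
\]
because $n\ge3$ and $a\le\frac12$. As $\sqrt t\,\omega=t^{(1+a)/2}q^{-a/2}$, we get $(\partial_t-\Delta)(\sqrt t\,\omega)\ge\frac12t^{-1/2}\omega$. The maximum principle for bounded functions on $[t_0,t]$ yields $\abs w\le C\sqrt{t_0}+C\sqrt t\,\omega$. We let $t_0\to0$ and apply \eqref{schauder}. Finally, when $T=\infty$, the formula \eqref{G} is invariant under dilations.
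\end{proof}

We can now describe all flows that stay close to the product. Let $\mathcal K$ be the kernel of $\cL$ in $\cX^2(\omega)$.

\begin{thm}\label{parametrization}
There is $\eps_0>0$ with the following properties. For each $\ell\in\mathcal K$ with $\norm\ell_{2,\omega}\le\eps_0$, there is a unique $w=w(\ell)$ with $\norm w_{2,\omega}\le2\eps_0$ and
\begin{equation}\label{fixed-point}
w=\ell+GQ(w).
\end{equation}
Its graph is a smooth MCF, and $\norm{w(\ell)}_{2,\omega}\le2\norm\ell_{2,\omega}$. The map $\ell\mapsto w(\ell)$ is injective and commutes with dilations. Its image contains every $w$ with $\norm w_{2,\omega}\le\eps_0/2$ whose graph is a MCF.
\end{thm}
\begin{proof}
Since $\omega\le1$, \eqref{Q1} shows that $GQ$ has Lipschitz constant at most $\frac12$ on the ball of radius $2\eps_0$, if $\eps_0$ is small. The contraction principle gives $w(\ell)$ and its bound. Applying $\cL$ to \eqref{fixed-point} gives \eqref{graph-eq}. Equivariance follows from uniqueness. The last assertion and injectivity follow from the formula $\ell=w-GQ(w)$.
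\end{proof}

The next lemma supplies elements of $\mathcal K$. For $h\in\cB$ define
\[
v_h(y,t)=\int_{\R^k}e^{iy\cdot\zeta-t\abs\zeta^2}(t\abs\zeta^2)^\mu\,h(-\log\abs\zeta^2)\frac{d\zeta}{\abs\zeta^k},
\qquad\ell_h=\sqrt t\,\phi(x/\sqrt t)\,v_h(y,t).
\]
The function $v_h$ is real and radial in $y$.

\begin{lem}\label{linear-solutions}
We have $\ell_h\in\mathcal K$ and $\norm{\ell_h}_{2,\omega}\le C$, uniformly in $h\in\cB$. The map $h\mapsto\ell_h$ is injective, and $\cD_\sigma\ell_h=\ell_{h(\cdot+\sigma)}$.
\end{lem}
\begin{proof}
The function $t^{-\mu}v_h$ solves the heat equation, so $\phi v_h$ solves \eqref{linear} with $F=0$. Injectivity follows from Fourier inversion. A change of variables gives
\[
v_h(e^{\sigma/2}y,e^\sigma t)=v_{h(\cdot+\sigma)}(y,t).
\]

It remains to prove the bound. By the last identity and \eqref{schauder}, it suffices to show that $\abs{v_h(y,1)}\le C\jb y^{-a}$, because $\jb\xi^{-1}\jb y^{-a}\le\jb{(\xi,y)}^{-a}$. Now $v_h(\cdot,1)$ is the Fourier transform of a function $g$ with
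\[
\abs g\le\abs\zeta^{2\mu-k}e^{-\abs\zeta^2},\qquad\abs{\nabla g}\le C\abs\zeta^{2\mu-k-1}e^{-\abs\zeta^2/2}.
\]
So it is bounded. For $\abs y\ge1$, split $g$ using the cutoff $\psi(\abs y\abs\zeta)$. The inner part contributes at most $C\abs y^{-2\mu}$. After one integration by parts, the outer part contributes at most
\[
\frac C{\abs y}\int_{\abs\zeta\ge1/\abs y}\abs\zeta^{2\mu-k-1}e^{-\abs\zeta^2/2}d\zeta\le\frac C{\abs y^a}\int_{\R^k}\abs\zeta^{2\mu-a-k}e^{-\abs\zeta^2/2}d\zeta.
\]
The last integral is finite, since $a<2\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Take any sufficiently small $\eps>0$. Let $w^h=w(\eps\ell_h)$, and let $\cN^h$ be its graph. For later use, note that
\begin{equation}\label{wh}
[w^{\lambda h}]_2\le C\eps\lambda\,\omega\qquad(h\in\cB,\ 0\le\lambda\le1).
\end{equation}

Part (b) follows from Theorem \ref{parametrization} and Lemma \ref{linear-solutions}. As $t\to0$, both $w^h$ and $\nabla w^h$ tend to zero locally uniformly away from the origin, and $\nabla w^h$ stays bounded. With Lemma \ref{graphs}, this gives (a).

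For (c), let $h_j\to h$. A subsequence of $w^{h_j}$ converges locally smoothly to some $w$ with $\norm w_{2,\omega}\le2\eps_0$. The corresponding sources $\sqrt t\,Q(w^{h_j})$ are bounded by $C\omega$. Hence they converge in $C_0(\Gamma)$ for each $(y,t)$. By dominated convergence in \eqref{G} and in the definition of $v_h$, we may pass to the limit in \eqref{fixed-point}. Uniqueness gives $w=w^h$.

For (d), suppose $O\in O(n+1)$ maps $\cN^h$ to $\cN^{h'}$. By (a) it preserves $\cC\times\R^k$. The cone $\cC$ is not a hyperplane: otherwise the maximum principle would give $\Gamma=\cC$, which is stable. So $O$ preserves the singular set $\{0\}\times\R^k$, and $O=(O_1,O_2)\in O(m+1)\times O(k)$. Letting $\abs y\to\infty$ in \eqref{wh}, we see that $O_1\Gamma=\Gamma$.

Thus $O$ acts on normal graphs over $S$, and this action commutes with $Q$ and $G$. By \eqref{fixed-point}, $\ell_{h'}=\pm\ell_h\circ O^{-1}$. Since $v_h$ is radial, this says
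\[
\phi\,v_{h'}=\pm(\phi\circ O_1^{-1})\,v_h.
\]
The functions $\phi$ and $\phi\circ O_1^{-1}$ have the same supremum norm, so $v_{h'}=\pm v_h$. Hence $h'=\pm h$, and both functions are nonnegative.
\end{proof}

\section{Formation of the singularity}\label{backward-section}

For $x\in\R^{m+1}$ with $x_{m+1}>-1$ and $z\in\mathbb S^k$, put
\[
\Phi(x,z)=(x_1,\dots,x_m,(1+x_{m+1})z)\in\R^{n+1},\qquad Y=\Phi(\{0\}\times\mathbb S^k).
\]
A hypersurface $P\subset B_{1/2}\subset\R^{m+1}$ generates the rotationally symmetric hypersurface $\widehat P=\Phi(P\times\mathbb S^k)$. Its mean curvature is
\begin{equation}\label{rotation}
H_{\widehat P}=H_P-\frac{k\,\nu\cdot e_{m+1}}{1+x_{m+1}}.
\end{equation}
The existence of closed flows with product tangent flows is known \cite{CLSZ}. We need precise information on the time-zero slice, so we give a direct construction.

\begin{prop}\label{incoming}
Let $\Sigma\subset\R^{m+1}$ be a nonflat self-shrinker asymptotic to a smooth cone $\cC$. There are $\beta\in(0,1)$ and closed embedded hypersurfaces $P_t\subset B_{1/2}$, $t\in[-T_0,0)$, such that $M_t=\widehat P_t$ is a smooth MCF with $\abs A\le C\abs t^{-1/2}$, and:
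\begin{enumerate}[label=(\alph*)]
\item at each point of $Y\times\{0\}$ the unique tangent flow is $\sqrt{-t}\,\Sigma\times\R^k$;
\item $P_t$ extends smoothly to $t=0$ away from the origin, $P_0\setminus\{0\}$ is embedded, and $\mathcal H^m(P_t\cap B_\delta)\le C\delta^m$ for $\abs t\le\delta^2$;
\item near the origin, $P_0$ is the normal graph over $\cC$ of a function $g_0$ with
\begin{equation}\label{rate}
\abs{\nabla^ig_0}\le C_i\abs x^{1+\beta-i}\qquad(i\ge0).
\end{equation}
\end{enumerate}
\end{prop}

The flow $\Sigma_t=\sqrt{-t}\,\Sigma$ has bounded geometry at scale $\rho$. Let
\[
L_\Sigma=\Delta_\Sigma-\tfrac12\xi\cdot\nabla+\abs{A_\Sigma}^2+\tfrac12.
\]
In the next few paragraphs, integrals and $L^2$ norms on $\Sigma$ carry the weight $e^{-\abs\xi^2/4}$. The identity $(\Delta-\frac12\xi\cdot\nabla)\abs\xi^2=2m-\abs\xi^2$ and an integration by parts give Ecker's inequality
\begin{equation}\label{ecker}
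\int\abs\xi^2z^2\le4m\int z^2+16\int\abs{\nabla z}^2.
\end{equation}
Together with Rellich's theorem, this shows that the self-adjoint operator $-L_\Sigma$ has discrete spectrum. We fix $\beta\in(0,1)$ such that $\beta/2$ is not an eigenvalue.

\begin{lem}\label{shrinker-inverse}
On $\{\Sigma_t\}_{t\in[-T,0)}$, the operator $\cL$ has a linear right inverse $G_1:\cX^0(\rho^\beta)\to\cX^2(\rho^\beta)$ whose norm is bounded independently of $T$.
\end{lem}
\begin{proof}
Let $\norm f_{0,\rho^\beta}\le1$, and extend $f$ by zero to $t<-T$. Put $s=-\log(-t)$ and $w=\sqrt{-t}\,u(x/\sqrt{-t},s)$. The equation $\cL w=f$ becomes
\[
\partial_su=L_\Sigma u+F,\qquad\abs F\le e^{-\beta s/2}\jb\xi^{\beta-1},\qquad s\in\R.
\]
Expand in eigenfunctions of $-L_\Sigma$. Integrate the modes with eigenvalue above $\beta/2$ from $s=-\infty$, and the finitely many others from $s=+\infty$. This gives a weak solution, linear in $F$, with $\norm{u(s)}_{L^2}\le Ce^{-\beta s/2}$. By local boundedness, $\abs u\le C_Re^{-\beta s/2}$ on $\Sigma\cap B_R$ for each $R$.

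For $\abs\xi\ge1$ we have $L_\Sigma\abs\xi^j=\frac{1-j}2\abs\xi^j+O(\abs\xi^{j-2})$. Choose $K$ large and then $R$ large. On $\{\abs\xi\ge R\}$, the function
\[
\bar u=e^{-\beta s/2}\big(\abs\xi^{1+\beta}-K\abs\xi^{\beta-1}\big)
\]
then satisfies
\[
(\partial_s-L_\Sigma)\bar u\ge\abs F,\qquad\bar u\ge\tfrac12e^{-\beta s/2}\abs\xi^{1+\beta}.
\]
For a large constant $C'\ge1$, the function $z=(\pm u-C'\bar u)_+$ on $\{\abs\xi\ge R\}$ vanishes on $\{\abs\xi=R\}$. Testing the equation with $z$ gives
\[
\frac12\frac d{ds}\norm z_{L^2}^2\le-\int\abs{\nabla z}^2+\big(\tfrac12+\sup\abs{A_\Sigma}^2\big)\int z^2\le-\norm z_{L^2}^2.
\]
The last step uses \eqref{ecker}, provided $R$ was chosen large enough. Since $\norm{z(s)}_{L^2}^2\le Ce^{-\beta s}$ and $\beta<2$, integrating from $-\infty$ gives $z=0$. Thus $\abs w\le C\rho^{1+\beta}$ for all $t<0$.

For $t\le-T$ we have $\cL w=0$. So the interior estimate bounds the weighted $C^{2,\alpha}$ norm of $w(\cdot,-T)$. Now \eqref{schauder} on $[-T,0)$ finishes the proof.
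\end{proof}

\begin{proof}[Proof of Proposition \ref{incoming}]
We first rotate about an axis at a large distance $R_0$, and dilate by $R_0^{-1}$ at the end. By \eqref{rotation}, we must solve
\[
V=H+\mathbf b\cdot\nu,\qquad\mathbf b(x)=-\frac{k\,e_{m+1}}{R_0+x_{m+1}}.
\]

\emph{Step 1: the reference family.} The link of $\cC$ bounds a region of $\mathbb S^m$. Truncate the cone over this region and round off the corners. Its boundary is a compact hypersurface $P_*\subset B_5$, smooth and embedded away from $0$, that agrees with $\cC$ in $B_3$.

For $t\in[-T,0)$, with $T$ small, define $S_t$ as follows. Over $P_*\cap\{\abs x\ge1\}$ it is the normal graph of
\[
\psi(\abs x)g_\Sigma+(1-\psi(\abs x))\,tH_{P_*},
\]
and further inside it is $\Sigma_t$. This family has bounded geometry at scale $\rho$. The error $E=H-V$ vanishes in $B_{1/2}$. Outside $B_{1/2}$ it is smooth up to $t=0$, and it vanishes at $t=0$. Hence $\norm E_{0,\rho^\beta}\le C\sqrt T$.

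\emph{Step 2: a right inverse on $S$.} Let $\delta$ be small, and let $T$ be small depending on $\delta$. Choose cutoffs on $\R^{m+1}$ as follows:
\begin{itemize}
\item $\chi_1=\psi(2\abs x/\delta)$ and $\chi_0=1-\chi_1$;
\item $\tilde\chi_1$ equals $1$ on $B_\delta$, is supported in $B_{1/2}$, and satisfies $\abs x^i\abs{D^i\tilde\chi_1}\le C_i/\abs{\log\delta}$ for $i\ge1$;
\item $\tilde\chi_0$ equals $1$ outside $B_{\delta/2}$ and vanishes on $B_{\delta/4}$.
\end{itemize}
Let $G_0$ be the solution operator for $\cL$ on $S\cap\{\abs x\ge\delta/8\}$ with zero initial and boundary values. Put
\[
G'f=\tilde\chi_1G_1(\chi_1f)+\tilde\chi_0G_0(\chi_0f).
\]
Then
\[
\cL G'f-f=[\cL,\tilde\chi_1]G_1(\chi_1f)+[\cL,\tilde\chi_0]G_0(\chi_0f).
\]

Let $\norm f_{0,\rho^\beta}\le1$. By Lemma \ref{shrinker-inverse}, the first commutator has norm at most $C/\abs{\log\delta}$. The function $w_0=G_0(\chi_0f)$ satisfies $\abs{w_0}\le C_\delta T$. On the support of $\tilde\chi_0$, its parabolic $C^{2,\alpha}$ norm is at most $C_\delta$. By interpolation, the parabolic $C^{0,\alpha}$ norms of $w_0$ and $\nabla w_0$ there are at most $C_\delta T^c$, for some $c>0$. The second commutator involves only these two quantities.

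Fix $\delta$ small. Then $\norm{\cL G'-1}\le\frac12$ for all small $T$. So $G'(\cL G')^{-1}$ is a right inverse of $\cL$, bounded independently of $T$.

\emph{Step 3: the nonlinear problem.} By the proof of Lemma \ref{graphs}, the graph of $w$ solves the forced flow if and only if
\[
\cL w=E+Q(w)+\mathbf b(x+w\nu)\cdot\nu_w,
\]
with $\nu_w$ as in \eqref{normal}. Consider a small ball in $\cX^2(\rho^\beta)$. Because $\rho$ is bounded and $\beta<1$, the last term is a map from this ball to $\cX^0(\rho^\beta)$ with size and Lipschitz constant at most $C/R_0$. By \eqref{Q1}, the Lipschitz constant of $Q$ is as small as we like if the ball is small. For $R_0$ large and $T$ small, the contraction principle gives a solution $w$ in the ball.

The terms $E$ and $\mathbf b\cdot\nu$, with all their derivatives at scale $\rho$, are $O(\rho^{\beta-1})$. Differentiating the equation and applying the interior estimates repeatedly gives
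\[
\abs{\nabla^i\partial_t^jw}\le C_{ij}\rho^{1+\beta-i-2j}\qquad(-T/2\le t<0).
\]
So $w$ extends smoothly to $t=0$ away from the origin. Since $S_0=P_*$, we obtain (b), and (c) with $g_0=w(\cdot,0)$. Under parabolic blow-up at a point of $Y$, the function $w$ tends to zero and the sphere factor becomes flat. This gives (a) and, with Lemma \ref{graphs}, completes the proof.
\end{proof}

\section{Mean curvature flows past the singularity}\label{forward-section}

Let $P_t$ and $M_t=\widehat P_t$, $t\le0$, be given by Proposition \ref{incoming}. Suppose $\Gamma$ is a connected unstable self-expander asymptotic to the same cone $\cC$. All norms in this section are taken at scale $\sqrt t$. Put
\[
\gamma=\frac1{2+\beta},\qquad\kappa=\min\Big\{\frac a4,\frac\beta{12}\Big\}.
\]

For small $t>0$, define a hypersurface $\bar P_t$ in three pieces. It equals $\Gamma_t$ where $\abs x\le t^\gamma$, and $P_0$ where $\abs x\ge2t^\gamma$. In between, it is the normal graph over $\cC$ of
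\[
\bar g=\psi(\abs x/t^\gamma)\,g_\Gamma+\big(1-\psi(\abs x/t^\gamma)\big)\,g_0.
\]
In the conical region, $\abs x$ refers to the base point on $\cC$. Our reference family is $S_t=\Phi(\bar P_t\times\mathbb S^k)$.

The difference $\bar g-g_\Gamma$ is supported where $t\le\abs x^{2+\beta}$. By \eqref{ends} and \eqref{rate}, for small $\abs x$ and $j\ge1$,
\begin{equation}\label{glue}
\abs{\nabla^i(\bar g-g_\Gamma)}\le C_i\abs x^{1+\beta-i},\qquad\abs{\nabla^i\partial_t^j(\bar g-g_\Gamma)}\le C_{ij}t^{1-j}\abs x^{-1-i}.
\end{equation}
Let $J_t$ be the map from $\Gamma_t$ to $\bar P_t$, defined near the origin, that is the identity on the inner piece and preserves base points on $\cC$ elsewhere. For $p=\Phi(0,z)\in Y$ and a small fixed $\delta_0$, we use the chart
\[
\Psi_p(x,y,t)=\Phi(J_tx,\exp_zy),\qquad(x,y)\in(\Gamma_t\times\R^k)\cap B_{\delta_0},
\]
to transfer functions between $S$ and the product flow of Section \ref{cone-section}.

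\begin{lem}\label{reference}
For small $\delta_0$ and $T$, the family $\{S_t\}_{t\in(0,T]}$ has bounded geometry at scale $\sqrt t$, and $[E]_0\le Ct^{2\kappa}$. Near a point $(X,t)$ of the product flow, $\Psi_p$ satisfies the hypothesis of Lemma \ref{graphs}(b) with
\[
\vartheta=C(\abs X+\sqrt t)^{\beta/2}.
\]
\end{lem}
\begin{proof}
On the support of $\bar g-g_\Gamma$ we have $\sqrt t/\abs x\le\abs x^{\beta/2}$. So \eqref{glue} shows that, after dilation by $t^{-1/2}$, each derivative of positive order of $J_t-\mathrm{id}$ is $O(\abs x^{\beta/2})$. The differential of $(x,y)\mapsto\Phi(x,\exp_zy)$ is within $C\abs X$ of a linear isometry, and its higher derivatives are bounded. This proves the claim about $\Psi_p$, and with it bounded geometry near $Y$. Away from $Y$, $S_t=M_0$ is smooth and static.

Where $\bar P_t=\Gamma_t$, \eqref{rotation} gives $E=O(1)$. Where $\abs x\ge t^\gamma/2$, both $H$ and $V$ are $O(\abs x^{-1})$, by \eqref{ends} and \eqref{glue}. The same bounds hold for the derivatives at scale $\sqrt t$. Hence $[E]_0\le Ct^{1/2-\gamma}\le Ct^{\beta/6}$.
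\end{proof}

\begin{lem}\label{closed-inverse}
For all small $T$, the operator $\cL$ on $\{S_t\}_{t\in(0,T]}$ has a right inverse $\cX^0(t^\kappa)\to\cX^2(t^\kappa)$ whose norm is bounded independently of $T$.
\end{lem}
\begin{proof}
Let $\delta\ll\delta_0$, and let $p_1,\dots,p_N$ be a maximal $\delta$-separated subset of $Y$. Choose a smooth, time-independent partition of unity $\chi_0,\dots,\chi_N$ on $\R^{n+1}$ and cutoffs $\tilde\chi_i$ equal to $1$ on $\operatorname{supp}\chi_i$. We arrange that $\tilde\chi_i$ is supported in $B_{4\delta}(p_i)$ for $i\ge1$, and that $\tilde\chi_0$ vanishes within distance $\delta/4$ of $Y$. The number of supports meeting any point is bounded in terms of $n$ alone. We take $T$ small depending on $\delta$. Then multiplication by each cutoff has norm bounded independently of $\delta$, and $S_t=M_0$ at distance at least $\delta/16$ from $Y$.

For $i\ge1$, let $G_i$ be the operator of Proposition \ref{right-inverse}(ii), transferred to $S$ by $\Psi_{p_i}$. Let $G_0$ be the solution operator for $\partial_t-\Delta$ on $M_0\cap\{\operatorname{dist}(\cdot,Y)\ge\delta/8\}$ with zero initial and boundary values. The maximum principle gives
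\[
\abs{G_0f}\le Ct^{\kappa+1/2}\norm f_{0,t^\kappa}.
\]
By interior Schauder estimates at scale $\sqrt t$, the map $\tilde\chi_0G_0$ is bounded from $\cX^0(t^\kappa)$ to $\cX^2(t^\kappa)$.

Set $G'f=\sum_{i\ge0}\tilde\chi_iG_i(\chi_if)$, and let $\cL_i$ be the operator of the product flow in the $i$-th chart. Then
\[
\cL G'f-f=\sum_{i\ge0}[\cL,\tilde\chi_i]G_i(\chi_if)+\sum_{i\ge1}\tilde\chi_i(\cL-\cL_i)G_i(\chi_if)-\tilde\chi_0\abs A^2G_0(\chi_0f).
\]
The cutoffs vary at the fixed scale $\delta$, while the norms are taken at scale $\sqrt t$. So the first and third terms have operator norm at most $C_\delta\sqrt T$. By Lemmas \ref{graphs}(b) and \ref{reference}, the second has operator norm at most $C\delta^{\beta/2}$. Fix $\delta$ small. For all small $T$ we then have $\norm{\cL G'-1}\le\frac12$, and $G'(\cL G')^{-1}$ is the desired inverse.
\end{proof}

\begin{prop}\label{correction}
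There is $\eps_1>0$ with the following property. Suppose a function $w_0$ on $S$ satisfies
\[
[w_0]_2\le\eps_1,\qquad[\cF(w_0)]_0\le Kt^{2\kappa}
\]
for some constant $K$, and $[w_0]_2=O(t^\kappa)$ locally uniformly away from $Y$. Then, for some $T>0$, there is $w_1$ with $[w_1]_2\le t^\kappa$ such that the graph of $w_0+w_1$ on $(0,T]$ is a regular continuation of $\{M_t\}_{t<0}$.
\end{prop}
\begin{proof}
Equation \eqref{graph-eq} for $w_0+w_1$ reads
\[
\cL w_1=\big(E-\cF(w_0)\big)+\big(Q(w_0+w_1)-Q(w_0)\big).
\]
The first bracket has norm at most $(C+K)T^\kappa$ in $\cX^0(t^\kappa)$. On the unit ball of $\cX^2(t^\kappa)$, the second bracket vanishes at $w_1=0$ and has Lipschitz constant at most $C(\eps_1+T^\kappa)$, by \eqref{Q1}. Choose $\eps_1$ small in terms of the bound in Lemma \ref{closed-inverse}, and then $T$ small. The contraction principle gives $w_1$. By Lemma \ref{graphs}, the graph $M_t$ of $w=w_0+w_1$ is a smooth closed embedded MCF with $\abs A\le Ct^{-1/2}$.

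We check smoothness across $t=0$ near a point of $M_0\setminus Y$. There $S_t=M_0$ for small $t>0$, and $[w]_2\le Ct^\kappa$. So $w$ and $\nabla w$ extend H\"older continuously by zero to $t=0$. For small $\abs t$, the flow is therefore locally the graph over a hyperplane of a continuous function $z$ whose spatial gradient is H\"older continuous in spacetime. For $t\ne0$, $z$ solves the graphical flow equation $\partial_tz=a^{ij}(Dz)D_{ij}z$.

Regard this as a linear equation with H\"older coefficients. Solve it on a small cylinder, with the values of $z$ on the parabolic boundary. By the maximum principle, applied first for $t\le0$ and then for $t\ge0$, the solution is $z$. Hence $z$ is a classical solution across $t=0$, and so it is smooth.

Finally, for $\abs t\le\delta^2$, the area of $M_t$ within distance $\delta$ of $Y$ is $O(\delta^m)$. So $\mathcal H^n\llcorner M_t$ is weakly continuous at $t=0$.
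\end{proof}

\begin{proof}[Proof of Theorem \ref{realization}]
Take $m=2$ and $k=n-2$, and let $\Sigma,\cC,\Gamma$ be given by Proposition \ref{unstable}. The incoming flow is that of Proposition \ref{incoming}. For $p\in Y$ and $h\in\cB$, let $w_p^h$ be the function $\psi(4\abs X/\delta_0)\,w^h$, transferred to $S$ by $\Psi_p$ and extended by zero. Write $\omega_p=\jb{(X-p)/\sqrt t}^{-a}$ for points $X\in S_t$.

We claim that, for $0\le\lambda\le1$,
\begin{equation}\label{one-bubble}
[w_p^{\lambda h}]_2\le C\eps\lambda\,\omega_p,\qquad[\cF(w_p^{\lambda h})]_0\le C\eps\lambda\,t^{2\kappa}.
\end{equation}
The first bound is \eqref{wh}. On cylinders where the cutoff is identically $1$, we use that $w^{\lambda h}$ solves the equation on the product flow. Lemmas \ref{graphs}(b) and \ref{reference} then give
\[
[\cF(w_p^{\lambda h})]_0\le C\eps\lambda(\abs X+\sqrt t)^{\beta/2}\omega\le C\eps\lambda\,t^{\min\{a/2,\,\beta/4\}}.
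\]
On the remaining cylinders we have $\omega_p\le Ct^{a/2}$, and the second bound follows from the first. This proves the claim.

Now fix the amplitude $\eps$ in the definition of $\cN^h$ so small that $C\eps\le\eps_1$. Proposition \ref{correction} applies to $w_0=w_p^h$. Call the resulting flow $\cM$.

Under the dilations $\cD_\sigma$ about $p$, as $\sigma\to-\infty$, the chart $\Psi_p$ converges locally smoothly to the inclusion of the product flow. The correction $w_1$ tends to zero, since $[w_1]_2\le t^\kappa$. The function $w_p^h$ becomes $\cD_\sigma w^h=w^{h(\cdot+\sigma)}$ on larger and larger sets. So if $\sigma_j\to-\infty$ and $h(\cdot+\sigma_j)\to g$, then Theorem \ref{model}(c) and interior estimates give
\[
\cD_{\sigma_j}(\cM-p)\to\cN^g\quad\text{locally smoothly for }t>0.
\]
Because $\cB$ is compact, the forward tangent flows at $p$ are exactly the $\cN^g$ with $g\in\mathcal A(h)$. Under blow-up at any other point of $Y$, $\omega_p$ tends to zero, and the limit is $\cN^0$.
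\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We keep the same incoming flow. Let $p_1,p_2,\dots$ be the distinct points of $Y'$, and let $h\in\cB$ have minimal period $\sigma_0$. Choose $\lambda_j>0$ inductively so that
\[
\sum_j\lambda_j\le1,\qquad\sum_{i<j}\lambda_i\lambda_j\abs{p_i-p_j}^{-a}<\infty.
\]
Set $w_0=\sum_jw_{p_j}^{\lambda_jh}$. By \eqref{one-bubble}, $[w_0]_2\le\eps_1$, and $[w_0]_2=O(t^{a/2})$ locally uniformly away from $Y$.

Every point is at distance at least $\frac12\abs{p_i-p_j}$ from $p_i$ or from $p_j$. Hence
\[
\omega_{p_i}\omega_{p_j}\le Ct^{a/2}\abs{p_i-p_j}^{-a}.
\]
Applying \eqref{Q2} to the partial sums gives
\[
[\cF(w_0)]_0\le\sum_j[\cF(w_{p_j}^{\lambda_jh})]_0+C\sum_{i<j}\lambda_i\lambda_j\omega_{p_i}\omega_{p_j}\le Kt^{2\kappa}.
\]
So Proposition \ref{correction} gives a regular continuation.

Under blow-up at $p_j$, the sum $\sum_{i\ne j}\lambda_i\omega_{p_i}$ tends to zero locally uniformly, by dominated convergence. As in the previous proof, the forward tangent flows at $p_j$ are therefore the flows $\cN^{\lambda_jh(\cdot+\sigma)}$, $\sigma\in\R$. By Theorem \ref{model}(b) and (d), they form a periodic orbit with minimal period $\sigma_0$, and no two distinct ones differ by a rotation.
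\end{proof}

\begin{proof}[Proof of Corollary \ref{universal}]
We use the Lipschitz version of the Bebutov--Kakutani theorem, due to Gutman--Jin--Tsukamoto \cite{GJT}. It states that a continuous $\R$-action on a compact metric space embeds equivariantly in $\cB$ if and only if its fixed point set embeds topologically in $[0,1]$.

Embed $K$ in $\cB$, and let $h\in K$ satisfy $\mathcal A(h)=K$. By Theorem \ref{model} and compactness, $g\mapsto\cN^g$ is an equivariant homeomorphism of $\cB$ onto its image. So Theorem \ref{realization} proves the first assertion.

For the second, take a sequence $g_j\in\cB$ in which every member of a countable dense set appears infinitely often. Place translates of the restrictions $g_j|_{[-j,j]}$ one after another along the negative axis, and join them by affine pieces of length $1$. Extend the result by a constant to the right. This gives $h\in\cB$ with $\mathcal A(h)=\cB$.
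\end{proof}

\appendix

\section{An unstable self-expander}

Hoffman--Mart\'in--White \cite[Theorems 1.1, 1.2 and 5.1]{HMW} proved the following. There is a smooth properly embedded self-shrinker $\Sigma\subset\R^3$ of positive genus, asymptotic to a smooth cone $\cC$, such that there are connected, smooth, properly embedded self-expanders of arbitrarily large genus asymptotic to $\cC$.

\begin{prop}\label{unstable}
For this $\Sigma$ and $\cC$, some connected self-expander $\Gamma$ asymptotic to $\cC$ is unstable.
\end{prop}
\begin{proof}
It suffices to bound the genus of a connected stable self-expander $\Gamma$ asymptotic to $\cC$. All constants below depend only on $\cC$.

By Huisken's monotonicity formula, the area ratios of $\Gamma$ are bounded. By comparison with spheres, $\Gamma_t$ lies within distance $2\sqrt t$ of $\cC$. As $t\to0$, $\Gamma_t$ converges smoothly to $\cC$ near the unit sphere. Pseudolocality \cite[Theorem 1.5]{INS} and the interior estimates of \cite{EH} therefore give $\abs{A_{\Gamma_t}}\le Ct^{-1/2}$ near the unit sphere, for $t$ less than a uniform constant. In other words, $\abs{A_\Gamma}\le C$ outside a fixed ball $B_R$.

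By \eqref{expander}, $\abs{\xi^\perp}\le C$ there. After increasing $R$, we may assume that $\abs{\xi^\top}\ge\abs\xi/2$ outside $B_R$. So for $r\ge R$, the surface $\Gamma\cap\bar B_r$ is connected and has the same genus as $\Gamma$. Its boundary curves have bounded geodesic curvature. By the coarea formula, their total length is bounded for some $r\in[R,2R]$.

The stability inequality
\[
\int\abs{A_\Gamma}^2\zeta^2e^{\abs\xi^2/4}\le\int\big(\abs{\nabla\zeta}^2+\tfrac12\zeta^2\big)e^{\abs\xi^2/4},
\]
with $\zeta=\psi(\abs\xi/2R)$, bounds $\int_{\Gamma\cap B_{2R}}\abs{A_\Gamma}^2$. The Gauss--Bonnet formula on $\Gamma\cap\bar B_r$ now bounds the genus.
\end{proof}

\end{document}
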